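\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\wcol}{wcol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\ltp}{ltp}
\newcommand{\CC}{\mathcal C}
\newcommand{\G}{\mathbf G}
\newcommand{\A}{\mathbf A}
\newcommand{\X}{\mathbf X}
\newcommand{\eps}{\varepsilon}

\title{First-order logic on nowhere dense classes\\ in constant parallel time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We give a deterministic algorithm that evaluates a fixed first-order formula on an $n$-vertex graph from a nowhere dense class in \emph{constant} time, on a CRCW PRAM with $O(n^{1+\eps})$ processors. If concurrent writes can be added up, it also counts the satisfying tuples within the same bounds.

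Pilipczuk, Siebertz and Toru\'nczyk obtained logarithmic time and polynomial work on classes of bounded expansion, and left the nowhere dense case open. Their algorithm rests on low treedepth colourings. Ours follows the approach of Reidl and Sullivan to subgraph counting. It needs only a vertex order with small weakly reachable sets, which we show how to find in constant time.

Together with Rossman's lower bound for cliques, this yields a dichotomy that needs no complexity assumption. On a subgraph-closed class, either every first-order property has $\mathsf{AC}^0$ circuits of size $O(n^{2+\eps})$, or no single polynomial suffices for all such properties. The first case holds exactly when the class is nowhere dense.
\end{abstract}

\section{Introduction}

The model checking problem asks whether a first-order sentence $\varphi$ holds in an $n$-vertex graph $G$. For fixed $\varphi$ it can be solved in constant parallel time by giving each assignment of the variables its own processor. This takes $n^{O(|\varphi|)}$ processors, and on general graphs the growth of the exponent is unavoidable: Rossman~\cite{Rossman} proved that constant-depth circuits for $k$-clique have size $\omega(n^{k/4})$.

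On sparse graphs far less work is needed, at least sequentially. Dvo\v{r}\'ak, Kr\'al' and Thomas~\cite{DKT} solve the problem in linear time on classes of \emph{bounded expansion}. Grohe, Kreutzer and Siebertz~\cite{GKS} solve it in time $O(n^{1+\eps})$ on \emph{nowhere dense} classes, where satisfying tuples can be counted as well~\cite{GS,vBS}. Among subgraph-closed classes these are the only tractable ones unless $\mathsf{FPT}=\mathsf{W}[1]$~\cite{DKT}. Tractability has recently been extended to monadically dependent classes, which may be dense~\cite{DMT}. On a nowhere dense class we can thus have constant time, or we can have almost linear work. We study whether we can have both.

Circuits whose depth is independent of $n$, and whose size is a polynomial of degree independent of $\varphi$, are known for bounded treedepth~\cite{ChenFlum} and for bounded degree~\cite{BT}. The most general parallel result we know of is due to Pilipczuk, Siebertz and Toru\'nczyk~\cite{PST}. On classes of effectively bounded expansion they construct circuits of size $f(\varphi)\,n^{O(1)}$ and depth $f(\varphi)+O(\log n)$, and they leave the extension to nowhere dense classes open. Their method computes a low treedepth colouring and uses it to eliminate quantifiers. Both limitations come from there. The colouring is built in logarithmically many rounds, and quantifier elimination of this kind is not available on nowhere dense classes~\cite{Discrepancy}.

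Reidl and Sullivan~\cite{RS} showed that such colourings can be avoided when counting subgraphs. They fix a linear order of the host graph and take an occurrence of the pattern apart by repeatedly removing the least vertex of a connected part. The vertices removed on the way to a vertex $v$ are all weakly reachable from $v$, so there are few choices for them. Parts that do not touch are counted by multiplying their counts and subtracting the \emph{defects}, that is, the placements in which they touch after all. Their motivation was practical. For us the method has a different advantage: its cost is polynomial in the size of the weakly reachable sets. We can therefore afford sets of size $n^{\delta}$, and we show that an order of this quality can be found in a constant number of rounds.

Our main result (Theorem~\ref{thm:pram}) is that on every nowhere dense class, every first-order formula can be evaluated in constant time with $O(n^{1+\eps})$ processors. Counting has the same cost on a machine that can sum concurrent writes. It follows that every first-order sentence has constant-depth circuits of size $O(n^{2+\eps})$ on such a class, which is almost linear in the size of the adjacency matrix (Corollary~\ref{cor:circuits}). This settles the case left open in~\cite{PST} and removes the $\log n$ term from the depth. To our knowledge the result is new even for planar graphs. It also shows that, for constant-depth circuits, nowhere denseness is \emph{unconditionally} the limit of tractability among subgraph-closed classes (Theorem~\ref{thm:dichotomy}).

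We use several ideas from other work. The recursion through neighbourhood covers, and the argument that bounds its depth, are those of~\cite{GKS}. Section~\ref{sec:patterns} proves a rank-preserving locality theorem in the tradition of~\cite{GKS,DMS}; its separate treatment of near and unrestricted moves and its use of greedy scattered sets follow Dreier and Toru\'nczyk~\cite{DT}. Inclusion--exclusion over distance patterns also appears in~\cite{GS}. Peeling in rounds is from~\cite{BE}, hashing by small moduli is from~\cite{FKS}, and improving an order one radius at a time is inspired by transitive-fraternal augmentations~\cite{Sparsity,GKS}. What is new is the constant-time construction of the order, and an implementation of the entire recursion in which all data is addressed through weakly reachable sets.

Section~\ref{sec:prelim} fixes notation and the machine model. Section~\ref{sec:patterns} decomposes the patterns that a formula can describe. Section~\ref{sec:algorithms} computes the order, builds the data structure and proves the main results. We close in Section~\ref{sec:discussion} with consequences and open questions.

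\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Graphs and logic}

Graphs are finite and simple. A \emph{coloured graph} $\G$ is a graph with a map from its vertices to a finite palette. Induced subgraphs inherit the colours. Formulas may use equality, adjacency and one unary predicate per colour. The \emph{ball} of radius $r$ around $v$ is the set of vertices at distance at most $r$ from $v$. The distance between two tuples is the least distance between their entries, and is $\infty$ if one of them is empty. Graph classes are closed under isomorphism, and a class is \emph{monotone} if it is closed under subgraphs.

\subsubsection*{Weak reachability, nowhere dense classes}

Let $\prec$ be a linear order on $V(G)$. The \emph{weakly $r$-reachable set} of a vertex $v$ is
\[
 W_r^\prec[v]=\{\min\nolimits_\prec Q \mid Q \text{ is a path of length at most $r$ starting at } v\}.
\]
Thus $W_0^\prec[v]=\{v\}$ and
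\begin{equation}\label{eq:wreach}
 W_{i+1}^\prec[v]=\{v\}\cup\{u\prec v \mid u\in W_i^\prec[w]\text{ for some neighbour $w$ of }v\}.
\end{equation}
The \emph{weak colouring number} $\wcol_r(G)$ is the minimum of $\max_v|W_r^\prec[v]|$ over all orders.

The \emph{$p$-subdivision} of a graph replaces each edge by a path with exactly $p$ inner vertices. A class $\CC$ is \emph{nowhere dense} if for every $p\ge0$ there is a complete graph whose $p$-subdivision is not a subgraph of any member of $\CC$. We need two known properties of such classes.

\begin{proposition}[Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{NOdM,Sparsity}, Zhu~\cite{Zhu}]\label{prop:nd}
Let $\CC$ be nowhere dense and $r\in\mathbb N$.
\begin{enumerate}
\item[(a)] For every $\delta>0$ there is a $c$ with $\wcol_r(G)\le c\,|V(G)|^\delta$ for all $G\in\CC$.
\item[(b)] There are an integer $t$ and a function $N$ with the following property. For all $G\in\CC$, $x\in\mathbb N$ and $Z\subseteq V(G)$ with $|Z|\ge N(x)$, there are a set $S$ of at most $t$ vertices and $x$ vertices of $Z\setminus S$ whose pairwise distances in $G-S$ exceed $r$.
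\end{enumerate}
\end{proposition}

\subsubsection*{Parallel machines and circuits}

A \emph{PRAM} consists of synchronous processors and a shared memory. Words have $O(\log n)$ bits. Each processor knows its index, has a constant number of registers, and can add, subtract, multiply, divide and compare words. Concurrent reads are allowed. Concurrent writes to one cell are allowed if they write the same value (the \emph{common} CRCW model). The \emph{size} of a machine is its number of processors plus its number of cells. A \emph{summing PRAM} has a second write instruction, which stores the sum of the values sent to a cell in that step.

Numbers such as $\lceil n^\delta\rceil$, for $1/\delta\in\mathbb N$, are found in constant time by letting each processor test one candidate. We also use a standard simulation (cf.~\cite{FRW}).

\begin{observation}\label{obs:min}
A \emph{min-write}, in which each cell receives the least value sent to it, can be simulated in time $O(1/\delta)$ at the cost of a factor $O(n^{2\delta})$ in size.
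\end{observation}
\begin{proof}
Write the values in base $b=\lceil n^\delta\rceil$ and treat their $O(1/\delta)$ digits in turn, most significant first. Each remaining writer marks its digit in an array of $b$ flags attached to the target cell. Then $b^2$ processors compare all pairs of flags to find the least marked digit, and the writers with another digit drop out. The writers that remain at the end agree.
\end{proof}

\noindent
\emph{Circuits} consist of AND, OR and NOT gates of unbounded fan-in, and their size is the number of wires. A circuit family \emph{decides $\varphi$ on $\CC$} if it gives the right answer on the adjacency matrix of every graph in $\CC$.

\subsubsection*{Conventions}

We fix a nowhere dense class $\CC$, a formula $\varphi$ and an $\eps>0$. Constants may depend on all three. Let $q$ be the quantifier rank of $\varphi$, let $k\ge2$ bound its number of free variables, and put
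\[
 \rho_j=4^j,\qquad K=k+q,\qquad R=k\rho_q,\qquad r=2R .
\]
The input is a graph $G\in\CC$ on $V=\{0,\dots,n-1\}$, coloured from a fixed palette. A PRAM receives the edges as a list of length $m$, which may contain repetitions and blanks. If it contains neither, then $m\le n\wcol_1(G)=O(n^{1+\eps})$.

\section{Pattern decomposition}\label{sec:patterns}

Our patterns are the types of tuples. This section concerns arbitrary coloured graphs and involves no parallelism. We show how to split a type into local pieces and how to delete a few vertices. Neither step increases the rank or the radii, so both can be used recursively.

\begin{definition}[Type, local type]\label{def:type}
Let $\bar a=(a_1,\dots,a_p)$, $p\ge0$, be a tuple in a coloured graph $\G$. Its \emph{atomic type} $\at_j(\bar a)$ records the colour of each entry and the distance of each pair of entries, where distances above $\rho_j$ are recorded as $\infty$. The \emph{type} and the \emph{local type} of rank $j$ are defined by $\tp_0(\bar a)=\ltp_0(\bar a)=\at_0(\bar a)$ and
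\begin{align*}
 \tp_{j+1}(\bar a)&=\bigl(\at_{j+1}(\bar a),\,T_1,\dots,T_p,\,T\bigr),\\
 \ltp_{j+1}(\bar a)&=\bigl(\at_{j+1}(\bar a),\,L_1,\dots,L_p\bigr),
\end{align*}
where
\begin{align*}
 T_i&=\{\tp_j(\bar ay)\mid \dist(a_i,y)\le3\rho_j\},\qquad T=\{\tp_j(\bar ay)\mid y\in V(\G)\},\\
 L_i&=\{\ltp_j(\bar ay)\mid \dist(a_i,y)\le3\rho_j\}.
\end{align*}
\end{definition}

\noindent
For a fixed palette, rank and length there are only finitely many objects of these shapes. We call all of them types or local types, whether or not they occur in some graph. Some data \emph{determines} other data if a computable function, independent of the graph, maps the former to the latter. The functions below are therefore finite tables. On atomic parts they act in the obvious way, also for types that occur nowhere.

\begin{observation}\label{obs:types}
\leavevmode
\begin{enumerate}
\item[(a)] $\tp_j(\bar a)$ determines which formulas of quantifier rank at most $j$ hold for $\bar a$.
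\item[(b)] $\tp_j(\bar a)$ determines $\ltp_j(\bar a)$.
\item[(c)] $\ltp_j(\bar a)$ determines the local type of rank $j$ of any tuple obtained by permuting or omitting entries.
\item[(d)] $\tp_{j+1}(\bar a)$ determines $\tp_j(\bar a)$, and $\ltp_{j+1}(\bar a)$ determines $\ltp_j(\bar a)$.
\item[(e)] A type or local type determines the corresponding one for any coarsening of the palette.
\end{enumerate}
\end{observation}
\begin{proof}
Each item follows by induction on $j$. For (d) with $j\ge1$, note that $3\rho_{j-1}\le\rho_j$. Hence the members of $T_i$ and $L_i$ record whether $\dist(a_i,y)\le3\rho_{j-1}$, and we keep those for which this holds.
\end{proof}

\subsection*{Pieces and defects}

\begin{lemma}\label{lem:local}
If $X$ contains the ball of radius $\rho_j$ around every entry of $\bar a$, then $\ltp_j(\bar a)$ is the same in $\G$ and in $\G[X]$.
\end{lemma}
\begin{proof}
Every path of length at most $\rho_j$ that starts at an entry lies in $X$. So the atomic types agree, and for $j\ge1$ the same vertices $y$ are within distance $3\rho_{j-1}$ of $a_i$ in both graphs. Since $3\rho_{j-1}+\rho_{j-1}=\rho_j$, the induction hypothesis applies to each such $\bar ay$.
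\end{proof}

\begin{lemma}\label{lem:sum}
If $\dist(\bar a,\bar b)>\rho_j$, then $\ltp_j(\bar a)$ and $\ltp_j(\bar b)$ determine $\ltp_j(\bar a\bar b)$.
\end{lemma}
\begin{proof}
This is clear for the atomic part, and hence for $j=0$. Let $j\ge1$ and $\dist(a_i,y)\le3\rho_{j-1}$. Then $\dist(\bar ay,\bar b)>\rho_j-3\rho_{j-1}=\rho_{j-1}$. By induction and Observation~\ref{obs:types}(c,d), the local type $\ltp_{j-1}(\bar a\bar by)$ is determined by $\ltp_{j-1}(\bar ay)$ and $\ltp_j(\bar b)$. So the set $L_i$ of $\bar a\bar b$ is obtained from the set $L_i$ of $\bar a$. The entries of $\bar b$ are symmetric.
\end{proof}

\noindent
We write $\oplus$ for the function given by Lemma~\ref{lem:sum}.

\begin{definition}[Pieces, defects]
Let $\tau$ be a local type of rank $q$ and length $p\ge1$. Its \emph{distance graph} has the vertices $1,\dots,p$ and joins two positions if $\tau$ records a finite distance between them. We call $\tau$ \emph{connected} if this graph is connected. Otherwise, let $I$ be the component of position $1$ and let $J$ be its complement. The \emph{pieces} of $\tau$ are its restrictions $\tau|_I$ and $\tau|_J$. A \emph{defect} of $\tau$ is a local type $\tau'$ of the same rank and length such that $\tau'|_I=\tau|_I$, $\tau'|_J=\tau|_J$, and the distance graph of $\tau'$ has an edge between $I$ and $J$.
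\end{definition}

\noindent
Let $\#\tau$ be the number of tuples of local type $\tau$ in $\G$. The next lemma is the recurrence of Reidl and Sullivan~\cite{RS}, with local types in place of ordered subgraphs.

\begin{lemma}\label{lem:defects}
Let $\tau$ be disconnected. If $\tau$ equals $\tau|_I\oplus\tau|_J$, with the positions put back in order, then
\[
 \#\tau=\#(\tau|_I)\cdot\#(\tau|_J)-\sum_{\tau'\text{ a defect of }\tau}\#\tau' .
\]
Otherwise $\#\tau=0$. Consequently, the counts of all local types of rank $q$ and length at most $k$ follow from those of the connected ones by a constant number of arithmetic operations.
\end{lemma}
\begin{proof}
The product counts the tuples whose restrictions to $I$ and $J$ have the local types $\tau|_I$ and $\tau|_J$. If the two restrictions are at distance more than $\rho_q$, the tuple has local type $\tau|_I\oplus\tau|_J$ by Lemma~\ref{lem:sum}. Every tuple of local type $\tau$ is of this kind. The other tuples counted by the product are exactly those whose local type is a defect. Finally, pieces and defects have fewer components than $\tau$, so the recurrence ends after fewer than $k$ levels.
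\end{proof}

\subsection*{From local types to types}

A type also records moves to distant vertices. We recover these from a constant number of marked vertices.

\begin{definition}[Landmarks]\label{def:landmarks}
A choice of \emph{rank-$j$ landmarks} in $\G$ gives, for every local type $\tau$ of rank $j$ and length one, a list of at most $K$ vertices of local type $\tau$ at pairwise distance more than $2\rho_j$. If the list has fewer than $K$ members, then every vertex of local type $\tau$ must be within distance $2\rho_j$ of one of them. The \emph{census} of the choice records the length of each list. \emph{Marking} the landmarks adds to the colour of each vertex the set of pairs $(\tau,i)$ such that the $i$th landmark for $\tau$ is within distance $\rho_j$ of it.
\end{definition}

\begin{lemma}\label{lem:landmarks}
Let $\G^0$ be a coloured graph. For $j<q$, obtain $\G^{j+1}$ from $\G^j$ by marking a choice of rank-$j$ landmarks of $\G^j$ with census $\sigma_j$. If $j\le q$ and $|\bar a|\le K-j$, then $\tp_j(\bar a)$ in $\G^0$ is determined by $\ltp_j(\bar a)$ in $\G^j$ together with $\sigma_0,\dots,\sigma_{j-1}$.
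\end{lemma}
\begin{proof}
The case $j=0$ is trivial. Suppose we know $\ltp_{j+1}(\bar a)$ in $\G^{j+1}$, where $|\bar a|\le K-j-1$. From here on all local types refer to $\G^j$. By Observation~\ref{obs:types}(d,e) we know $\ltp_j(\bar a)$ and the sets $L_i$. Let $\Lambda$ be the set of those $\tau$ that have a landmark at distance more than $\rho_j$ from $\bar a$. We can read off $\Lambda$ from $\sigma_j$ and the colours of $\bar a$ in $\G^{j+1}$.

\begin{claim}
$\{\ltp_j(\bar ay)\mid y\in V(\G^j)\}=\bigcup_iL_i\ \cup\ \{\ltp_j(\bar a)\oplus\tau\mid\tau\in\Lambda\}$.
\end{claim}
\begin{proof}
The right side is contained in the left by Lemma~\ref{lem:sum}, applied to $\bar a$ and a distant landmark. Conversely, let $\dist(\bar a,y)>3\rho_j$ and $\tau=\ltp_j(y)$. Then $\ltp_j(\bar ay)=\ltp_j(\bar a)\oplus\tau$, and we must show that $\tau\in\Lambda$. Suppose all landmarks for $\tau$ are within distance $\rho_j$ of $\bar a$. No entry of $\bar a$ is that close to two of them, so there are at most $|\bar a|<K$. Hence $y$ is within distance $2\rho_j$ of a landmark, and within $3\rho_j$ of $\bar a$. This is a contradiction.
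\end{proof}

\noindent
By induction, $\ltp_j(\bar ay)$ and $\sigma_0,\dots,\sigma_{j-1}$ determine $\tp_j(\bar ay)$ in $\G^0$. Applying this function to the sets $L_i$ gives the sets $T_i$. Applying it to the set in the claim gives $T$.
\end{proof}

\subsection*{Deleting vertices}

\begin{definition}[Deletion, trace]
Let $\bar s$ be a tuple of distinct vertices in a coloured graph $\X$. We obtain $\X\ominus\bar s$ by deleting these vertices, after adding to the colour of every other vertex its distance in $\X$ to each of them. Distances above $\rho_q$ are recorded as $\infty$. The \emph{trace} of a tuple $\bar a$ says which of its entries equal which entries of $\bar s$. The remaining entries form the tuple $\bar a^\circ$.
\end{definition}

\begin{lemma}\label{lem:delete}
For $j\le q$, the type $\tp_j(\bar a)$ in $\X$ is determined by $\at_q(\bar s)$ in $\X$, the trace of $\bar a$, and $\tp_j(\bar a^\circ)$ in $\X\ominus\bar s$.
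\end{lemma}
\begin{proof}
Let $\A=\X\ominus\bar s$. For vertices $a,b$ of $\A$ we have
\[
 \dist_\X(a,b)=\min\Bigl\{\dist_\A(a,b),\ \min_i\bigl(\dist_\X(a,s_i)+\dist_\X(s_i,b)\bigr)\Bigr\}.
\]
Distances up to $\rho_q$ that involve an entry of $\bar s$ are recorded in the colours or in $\at_q(\bar s)$. This gives the atomic part and settles $j=0$.

Consider rank $j+1\le q$ and apply the induction hypothesis to the tuples $\bar ay$. If $y$ is an entry of $\bar s$, the required data is available by Observation~\ref{obs:types}(d), and we know which entries of $\bar a$ are within distance $3\rho_j\le\rho_q$ of $y$. For the other vertices $y$, the types $\tp_j(\bar a^\circ y)$ in $\A$ form the set $T$ of $\bar a^\circ$. Together this yields the set $T$ of $\bar a$.

It remains to find the contribution of the vertices of $\A$ to $T_i$. Such a vertex $y$ satisfies $\dist_\X(a_i,y)\le3\rho_j$ if and only if a path of at most this length joins $a_i$ to $y$ either inside $\A$ or through an entry of $\bar s$. The types arising in the first way are listed in the set that belongs to $a_i$ in $\tp_{j+1}(\bar a^\circ)$; there are none if $a_i$ is an entry of $\bar s$. The types arising in the second way can be picked out of the set $T$ of $\bar a^\circ$ by the colour of $y$.
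\end{proof}

\section{The algorithms}\label{sec:algorithms}

We first compute an order of $G$ with small weakly reachable sets. From it we build a tree of constant depth whose nodes are overlapping subgraphs of $G$. We then compute and count types in all nodes of one level at once. At the end we translate the algorithm into circuits and prove the converse.

\subsection*{Computing the order}

Let $\delta$ be a small constant with $1/\delta\in\mathbb N$, to be chosen later. By Proposition~\ref{prop:nd}(a) we can compute from $n$ an integer
\[
 d=O(n^\delta)\qquad\text{with}\qquad d\ge\max\{7,\ \log_2n,\ n^\delta,\ \wcol_r(G)\}.
\]
A min-write then costs a factor $O(d^2)$ in size. Exponents of $d$ written as $O(1)$ may depend on $r$, but not on $\delta$.

A \emph{table} for a set $S\subseteq V$ consists of a modulus $p$ under which the elements of $S$ are distinct, and an array that holds each $w\in S$ in slot $w\bmod p$. One processor can test membership in a table in constant time.

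\begin{lemma}\label{lem:hash}
Let sets $S(v)\subseteq V$, for $v\in V$, be given by a list of $M$ pairs $(v,w)$, possibly with repetitions and blanks. Let $t\ge1$ be an integer. In constant time and size $(n+M)(dt)^{O(1)}$ we can, for each $v$, either build a table for $S(v)$ with modulus at most $dt^2$ or report failure. Failure is reported only if $|S(v)|>t$.
\end{lemma}
\begin{proof}
Let $P=dt^2$. For every pair $(v,w)$ and every $p\le P$, a processor min-writes $w$ to the cell $(v,p,w\bmod p)$ and reads the cell back. If it finds another value, it flags $(v,p)$. For each $v$ we keep the least unflagged modulus, if there is one.

Suppose $|S(v)|\le t$ and all moduli are flagged. The product of the positive differences between elements of $S(v)$ is less than $n^{t^2}\le2^P$, and it is divisible by every $p\le P$. This is impossible, since $\operatorname{lcm}(1,\dots,P)\ge2^P$ for $P\ge7$~\cite{Nair}.
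\end{proof}

\noindent
We represent an order by giving each vertex a one-word key, so no sorting is needed.

\begin{lemma}\label{lem:peel}
Let $F$ be a graph on $V$, given by a list of $M$ edges, that has an orientation with out-degrees at most a known integer $h\ge1$. In constant time and size $(n+M)(dh)^{O(1)}$ we can compute an order in which every vertex has at most $4h^2d^3$ earlier neighbours in $F$.
\end{lemma}
\begin{proof}
Let $U_0=V$. In round $i=0,1,\dots$ apply Lemma~\ref{lem:hash} with $t=2hd$ to the neighbourhoods in $F[U_i]$. Let $U_{i+1}$ be the set of vertices of $U_i$ for which it fails. These vertices have degree more than $2hd$ in $F[U_i]$, and this graph has at most $h|U_i|$ edges. Hence $|U_{i+1}|<|U_i|/d$ unless $U_i$ is empty. As $d\ge n^\delta$, no vertex is left after $1/\delta$ rounds.

Order the vertices so that those removed in later rounds come first, breaking ties by name. If $v$ is removed in round $i$, its earlier neighbours lie in $U_i$. They fit in a table, so there are at most $dt^2=4h^2d^3$ of them.
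\end{proof}

\noindent
The next lemma is what allows us to pass from radius $i$ to radius $i+1$. An order that is good for radius $i$ can be very poor for radius $i+1$. But its reachability relation at radius $i+1$ is still a sparse graph, and peeling that graph repairs the order.

\begin{lemma}\label{lem:improve}
Let $i<r$, and let $\prec$ be an order with $|W_i^\prec[v]|\le\Delta$ for all $v$. Let $F$ be the graph that joins distinct vertices $u,v$ whenever $u\in W_{i+1}^\prec[v]$.
\begin{enumerate}
\item[(a)] $F$ has an orientation with out-degrees at most $d(\Delta+1)$.
\item[(b)] If every vertex has at most $\Delta'$ earlier neighbours in $F$ under an order $\prec'$, then $|W_{i+1}^{\prec'}[v]|\le1+\Delta\Delta'$ for all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix an order $\prec^*$ whose weakly $r$-reachable sets $W^*[\cdot]$ have size at most $d$. It is used only in the analysis. Consider an edge of $F$, witnessed by a path $Q$ in $G$ from $v$ to $u$ of length at most $i+1$ with $\min_\prec Q=u$. Let $y=\min_{\prec^*}Q$, so that $y\in W^*[u]\cap W^*[v]$. If $y=v$, orient the edge from $u$ to $v$. Otherwise the part of $Q$ from $y$ to $u$ has length at most $i$, hence $u\in W_i^\prec[y]$, and we orient the edge from $v$ to $u$. In both cases, the out-neighbours of a vertex $x$ lie in
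\[
 W^*[x]\ \cup\bigcup_{y\in W^*[x]}W_i^\prec[y],
\]
and this set has at most $d+d\Delta$ elements.

(b) Let $u\ne v$, and let $Q$ be a path in $G$ from $v$ to $u$ of length at most $i+1$ with $\min_{\prec'}Q=u$. Let $z=\min_\prec Q$. If $z$ is an end of $Q$, then $uv$ is an edge of $F$, and $u\prec'v$. If $z$ is an inner vertex, then $z\in W_i^\prec[v]$, the pair $uz$ is an edge of $F$, and $u\prec'z$. Since $v\in W_i^\prec[v]$, in both cases $u$ is an earlier $F$-neighbour of some vertex of $W_i^\prec[v]$. There are at most $\Delta\Delta'$ such vertices $u$.
\end{proof}

\begin{lemma}\label{lem:order}
In constant time and size $(n+m)\,d^{O(1)}$ we can compute an order $\prec$ of $G$ and, for every vertex $v$, a table for $W_r^\prec[v]$ with modulus $d^{O(1)}$.
\end{lemma}
\begin{proof}
For $i=0,\dots,r$ we compute an order whose weakly $i$-reachable sets have size at most $\Delta_i=d^{O(1)}$, together with tables for these sets. For $i=0$ any order will do, with $\Delta_0=1$.

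Given the order and tables for $i<r$, we list the edges of the graph $F$ of Lemma~\ref{lem:improve}. By \eqref{eq:wreach} this takes one processor for each edge of $G$, each direction and each table slot. We apply Lemma~\ref{lem:peel} to $F$ with $h=d(\Delta_i+1)$. By Lemma~\ref{lem:improve}, the new order has weakly $(i+1)$-reachable sets of size at most $\Delta_{i+1}:=1+4h^2d^3\Delta_i$. We build its tables for the radii $1,\dots,i+1$ in turn. Each time we list the sets by \eqref{eq:wreach} and apply Lemma~\ref{lem:hash} with $t=\Delta_{i+1}$.
\end{proof}

\subsection*{The cluster tree}

From now on $\prec$ is the order of Lemma~\ref{lem:order}, we write $W[v]=W_r^\prec[v]$, and $P=d^{O(1)}$ bounds the moduli of the tables. The following tree plays the role of the elimination trees in~\cite{RS}. Its branches may overlap, and its deleted vertices follow the splitter strategy of~\cite{GKS}.

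\begin{definition}[Cluster tree]
The nodes of the \emph{cluster tree} are sequences of vertices, called their \emph{centres}. Each node $\alpha$ has a \emph{cluster} $X_\alpha$ and an \emph{arena} $A_\alpha\subseteq X_\alpha$. The root is the empty sequence, and its cluster and arena are both $V$.

A node $\alpha$ has a child $\alpha z$ for every $z\in A_\alpha$. The cluster $X_{\alpha z}$ consists of the vertices found by a breadth-first search of depth $r$ from $z$ in the graph $G[\{v\in A_\alpha\mid v\succeq z\}]$. We fix a search tree for it.

Write $\alpha z=z_1\dots z_i$. For each $h\le i$ the vertex $z_i$ lies in the cluster of $z_1\dots z_h$. Let $Q_{hi}$ be the path from $z_i$ to $z_h$ in the search tree of that cluster. The tuple $\bar s_{\alpha z}$ lists the vertices of $X_{\alpha z}$ that lie on one of $Q_{1i},\dots,Q_{ii}$. The other vertices of $X_{\alpha z}$ form the arena $A_{\alpha z}$.

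The \emph{home} of $v\in A_\alpha$ is the least vertex, under $\prec$, of the ball of radius $R$ around $v$ in $G[A_\alpha]$.
\end{definition}

\begin{lemma}\label{lem:tree}
\leavevmode
\begin{enumerate}
\item[(a)] If $z$ is the home of $v\in A_\alpha$, then $X_{\alpha z}$ contains the ball of radius $R$ around $v$ in $G[A_\alpha]$.
\item[(b)] If $v\in X_\alpha$, then all centres of $\alpha$ lie in $W[v]$.
\item[(c)] There is an $\ell$, depending only on $\CC$ and $r$, such that every node has fewer than $\ell$ centres.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Every vertex of the ball is joined to $z$ by a walk through $v$ that stays in the ball and has length at most $2R=r$. No vertex of the ball precedes $z$.

(b) The vertex $v$ lies in the cluster of every prefix $z_1\dots z_h$ of $\alpha$. The search tree of that cluster joins $v$ to $z_h$ by a path of length at most $r$ whose least vertex is $z_h$.

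(c) Take $t$ and $N$ from Proposition~\ref{prop:nd}(b) and let $\ell=N(2t+2)$. Suppose $z_1\dots z_\ell$ is a node, and write $X_i$ and $A_i$ for the cluster and arena of $z_1\dots z_i$. We have $X_{i+1}\subseteq A_i\subseteq X_i$ and $z_i\in X_i\setminus A_i$, so the centres are distinct. Hence there are a set $S$ of at most $t$ vertices and indices $i_1<\dots<i_{2t+2}$ whose centres avoid $S$ and have pairwise distance more than $r$ in $G-S$.

For $h<i$, the path $Q_{hi}$ lies in $X_h$ and avoids $A_i$, so it avoids every $X_{h'}$ with $h'>i$. The $t+1$ paths $Q_{i_1i_2},Q_{i_3i_4},\dots,Q_{i_{2t+1}i_{2t+2}}$ are therefore pairwise disjoint, and one of them avoids $S$. It has length at most $r$, which is a contradiction.
\end{proof}

\noindent
Part (b) corresponds to the observation in~\cite{RS} that root paths lie in weakly reachable sets. It gives us a memory layout that needs no sorting or compaction. We reserve a \emph{record} of $O(1)$ words for each vertex $v$ and each sequence of fewer than $\ell$ slots in the table of $v$. If $v\in X_\alpha$, then the pair $(\alpha,v)$ owns the record given by $v$ and the slots of the centres of $\alpha$. One processor can translate between pairs and addresses in constant time, or detect that a pair has no address. Flags in the record say whether $v\in X_\alpha$ and whether $v\in A_\alpha$. Data about the node $\alpha$ itself is kept in the record of $\alpha$ and its last centre, or in one extra record for the root.

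We assign one processor to every record. We also assign one to every combination of a listed edge $vw$, taken in either direction, and a record of $v$. In constant time these processors can pass a value from $(\alpha,v)$ to $(\alpha,w)$, along all edges and in all nodes at once, keeping the minimum at each destination. We call this a \emph{propagation step}. With min-writes the total size is
\begin{equation}\label{eq:size}
 O\bigl((n+m)\,P^\ell d^2\bigr).
\end{equation}

\begin{lemma}\label{lem:build}
The cluster tree, including the tuples $\bar s_\alpha$ and all homes, can be built in constant time and size~\eqref{eq:size}.
\end{lemma}
\begin{proof}
We build the fewer than $\ell$ levels one after another. The homes in all arenas of a level are found by $R$ propagation steps on the keys of $\prec$. The searches from all pairs $(\alpha,z)$ with $z\in A_\alpha$ take $r$ propagation steps, in which each newly found vertex stores the least vertex that found it as its parent. By Lemma~\ref{lem:tree}(b), every vertex found has a record for $\alpha z$. One processor per child then follows $O(\ell r)$ parent pointers to obtain $\bar s_{\alpha z}$, and each record compares its vertex with this tuple.
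\end{proof}

\subsection*{Evaluating and counting}

The procedure below treats all nodes $\alpha$ of depth $i$ in parallel. When it is called, each such node holds a coloured graph $\A_\alpha$, which is $G[A_\alpha]$ with colours from a common palette of constant size. At the root this is the input graph.

\begin{center}
\begin{minipage}{0.93\textwidth}
\hrule\smallskip
\textbf{Procedure} $\textsc{Prepare}(i)$
\smallskip\hrule\smallskip
If $i=\ell$, return. Otherwise put $\A_\alpha^0:=\A_\alpha$, and for $j=0,\dots,q$ do:
\begin{enumerate}
\item For each child $\alpha z$, let $\X_{\alpha z}$ be $\A_\alpha^j[X_{\alpha z}]$ with one more bit in each colour, which says whether the home of the vertex is $z$. Store $\at_q(\bar s_{\alpha z})$, taken in $\X_{\alpha z}$, and put $\A_{\alpha z}:=\X_{\alpha z}\ominus\bar s_{\alpha z}$.
\item Call $\textsc{Prepare}(i+1)$.
\item If $j<q$, compute $\ltp_j(v)$ in $\A_\alpha^j$ for all $v\in A_\alpha$. Choose rank-$j$ landmarks, store their census, and mark them to obtain $\A_\alpha^{j+1}$.
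\end{enumerate}
On a summing PRAM, finish by counting the tuples of each type in $\A_\alpha$.
\smallskip\hrule
\end{minipage}
\end{center}

\begin{lemma}\label{lem:prepare}
$\textsc{Prepare}(i)$ runs in constant time and size~\eqref{eq:size}. When it returns, the following holds for every node $\alpha$ of depth $i$.
\begin{enumerate}
\item[(a)] Given a tuple $\bar a$ of at most $k$ vertices of $A_\alpha$, one processor can compute $\tp_q(\bar a)$ in $\A_\alpha$ in constant time.
\item[(b)] On a summing PRAM, the node stores for each type of rank $q$ and length at most $k$ the number of tuples of that type in $\A_\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use downward induction on $i$. There are no nodes of depth $\ell$, so let $i<\ell$. The tuples $\bar s_{\alpha z}$ have length at most $\ell(r+1)$, and there are constantly many calls in total. Hence all palettes have constant size, and the finite tables of Section~\ref{sec:patterns} can be made part of the program.

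Step 1 takes a constant number of searches of depth $\rho_q$ in each cluster, and so a constant number of propagation steps. Step 2 takes constant time by induction.

\begin{claim}
After step 2, one processor can compute $\ltp_q(\bar a)$ in $\A_\alpha^j$ in constant time, for any tuple $\bar a$ of at most $k$ vertices of $A_\alpha$.
\end{claim}
\begin{proof}
By induction and Lemma~\ref{lem:delete}, the processor can compute rank-$q$ types of tuples of length at most $k$ in each $\X_{\alpha z}$. By Observation~\ref{obs:types}(b,e) it can therefore compute their local types in $\A_\alpha^j[X_{\alpha z}]$.

It first decides for every two entries $a,b$ whether their distance in $G[A_\alpha]$ is at most $\rho_q$. Let $z$ be the home of $a$. By Lemma~\ref{lem:tree}(a), the answer is no if $b\notin X_{\alpha z}$, and otherwise it can be read from the type of $(a,b)$ in $\X_{\alpha z}$. This splits $\bar a$ into subtuples with connected local types, at pairwise distance more than $\rho_q$.

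Consider one such subtuple, with first entry $a$, and let $z$ be the home of $a$. All its entries are within distance $(k-1)\rho_q$ of $a$. The balls of radius $\rho_q$ around them thus lie in the ball of radius $R$ around $a$, and hence in $X_{\alpha z}$. By Lemma~\ref{lem:local} the local type of the subtuple can be computed in that cluster. Lemma~\ref{lem:sum} and Observation~\ref{obs:types}(c) combine the results.
\end{proof}

\noindent
In step 3 the processor of $(\alpha,v)$ obtains $\ltp_j(v)$ from the claim and Observation~\ref{obs:types}(d). For each of the constantly many local types $\tau$ we choose landmarks greedily, in $K$ rounds. In each round, the vertices of local type $\tau$ that are not within distance $2\rho_j$ of an earlier landmark for $\tau$ min-write their names to the record of $\alpha$. The winner, if there is one, becomes the next landmark, and a search of depth $2\rho_j$ from it updates the distances. The resulting lists satisfy Definition~\ref{def:landmarks}, and the same searches provide the marks.

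The last pass of the loop leaves the claim valid for $\A_\alpha^q$. Lemma~\ref{lem:landmarks} and the stored censuses turn $\ltp_q(\bar a)$ in $\A_\alpha^q$ into $\tp_q(\bar a)$ in $\A_\alpha$. This proves (a). It also covers an empty arena, which has no children and only the empty tuple.

For (b), let $\tau$ be a connected local type over the palette of $\A_\alpha^q$. Let $n_z(\tau)$ be the number of tuples in $X_{\alpha z}$ whose first entry has home $z$ and whose local type in $\A_\alpha^q[X_{\alpha z}]$ is $\tau$. A tuple that has a connected local type in a cluster also has one in the arena. As in the claim, if its first entry has home $z$, then a tuple with a connected local type in the arena lies in $X_{\alpha z}$ and has the same local type there. Hence, in $\A_\alpha^q$,
\[
 \#\tau=\sum_{z\in A_\alpha}n_z(\tau).
\]
The tuples in $X_{\alpha z}$ correspond bijectively to the pairs of a trace and a tuple of matching length in $A_{\alpha z}$. The home bit is part of the colours. By Lemma~\ref{lem:delete}, the number $n_z(\tau)$ is therefore a sum of constantly many counts stored at $\alpha z$. One summing write per $\tau$ computes $\#\tau$ in all nodes of depth $i$. Lemma~\ref{lem:defects} gives the counts of the disconnected local types, and the empty tuple has count one. Finally, Lemma~\ref{lem:landmarks} groups the local types of $\A_\alpha^q$ into the types of $\A_\alpha$. All counts are at most $n^k$ and fit in a word.
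\end{proof}

\begin{theorem}\label{thm:pram}
Let $\CC$ be a nowhere dense class, $\varphi(\bar x)$ a first-order formula and $\eps>0$. There is a deterministic PRAM algorithm of size $O((n+m)\,n^\eps)$ that preprocesses any coloured graph $G$ from $\CC$ in constant time. Afterwards one processor can decide in constant time whether $G\models\varphi(\bar a)$, for any given tuple $\bar a$. On a summing PRAM, the algorithm also computes the number of tuples that satisfy $\varphi$.

In particular, every first-order sentence can be decided on $\CC$ in constant time with $O(n^{1+\eps})$ processors.
\end{theorem}
\begin{proof}
Apply Lemmas~\ref{lem:order} and~\ref{lem:build} and call $\textsc{Prepare}(0)$. The statements follow from Lemma~\ref{lem:prepare} and Observation~\ref{obs:types}(a). The size is $O((n+m)d^{\,e})$ for an exponent $e$ that depends only on $r$ and $\ell$. Neither of these depends on $\delta$, so we may choose $\delta\le\eps/e$.
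\end{proof}

\subsection*{Circuits}

\begin{corollary}\label{cor:circuits}
Let $\CC$ be nowhere dense and $\eps>0$. Every first-order sentence is decided on $\CC$ by circuits of constant depth and size $O(n^{2+\eps})$. If majority gates are allowed, then circuits with the same bounds count the tuples that satisfy a given first-order formula.
\end{corollary}
\begin{proof}
Let $\gamma>0$ be small. We first turn the adjacency matrix into a short edge list. To do so we run the procedure of Lemma~\ref{lem:peel} on $F=G$ with $h=d$. This is allowed because $\wcol_1(G)\le d$.

On a matrix, the hashing step can be wired directly. For each vertex $v$, modulus $p$, residue and bit position, two OR gates test whether some remaining neighbour of $v$ with that residue has a $0$, respectively a $1$, in that position of its name. A collision occurs exactly when both gates fire for some position. If there is no collision, the gates spell out the content of the slot. All rounds together have constant depth and size $n^2d^{O(1)}$. Every edge appears in the table of an end that is removed no later than the other end. The tables thus form an edge list with blanks, of length $n\,d^{O(1)}$. For small $\delta$ this length is $O(n^{1+\gamma})$, and the size so far is $O(n^{2+\gamma})$.

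Theorem~\ref{thm:pram} now gives a PRAM of size $M=O(n^{1+2\gamma})$. We simulate each of its constantly many steps in constant depth, as in~\cite{SV}. For reads and common writes we compare the address used by each processor with the address of each cell and take ORs, which costs $O(M^2\log n)$ wires. For arithmetic we cut words into constantly many digits of $\lfloor(\log_2n)/4\rfloor$ bits and use the schoolbook algorithms, with truth tables for the operations on at most three digits. This costs $O(n)$ wires per processor.

For a summing write, each cell adds $M$ words, of which those not addressed to it are masked to zero. Iterated addition has constant-depth majority circuits of polynomial size~\cite{CSV}. A tree of such adders with fan-in $n^\gamma$ has constant depth and size $Mn^{O(\gamma)}$ per cell. The total size is $n^{2+O(\gamma)}$, and we choose $\gamma$ accordingly.
\end{proof}

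\noindent
If the constants and the function in Proposition~\ref{prop:nd} are computable, then the PRAM program and its time bound are computable from $\varphi$ and $\eps$. For fixed $\eps$ we then obtain circuits of size $f(\varphi)\,n^{2+\eps}$ and depth $f(\varphi)$ for a computable $f$. This is the parameterized form considered in~\cite{PST}.

For the converse we need one more published result.

\begin{proposition}[Rossman~\cite{Rossman}]\label{prop:rossman}
For every fixed $\kappa\ge5$, constant-depth circuits that decide whether a graph on $\nu$ vertices contains a clique of size $\kappa$ have size $\omega(\nu^{\kappa/4})$.
\end{proposition}

\begin{theorem}\label{thm:dichotomy}
For a monotone graph class $\CC$ the following are equivalent.
\begin{enumerate}
\item $\CC$ is nowhere dense.
\item For every $\eps>0$, every first-order sentence is decided on $\CC$ by circuits of constant depth and size $O(n^{2+\eps})$.
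\item There is a $c$ such that every first-order sentence is decided on $\CC$ by circuits of constant depth and size $O(n^c)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Corollary~\ref{cor:circuits} shows that (1) implies (2), and (2) clearly implies (3). Suppose that (3) holds and (1) fails. As $\CC$ is monotone, there is a $p$ such that $\CC$ contains all subgraphs of the $p$-subdivisions of all complete graphs. Fix an integer $\kappa\ge\max\{5,8c\}$. Let $\varphi$ state that there are $\kappa$ vertices, each of degree at least three, whose pairwise distances are exactly $p+1$.

Given a graph $H$ on $\nu$ vertices, take the $p$-subdivision of $K_\nu$ and delete the edges of those paths that correspond to non-edges of $H$. The resulting graph $G$ lies in $\CC$ and has $n=\nu+p\binom{\nu}{2}$ vertices. Each entry of its adjacency matrix is either zero or an entry of the matrix of $H$. Only vertices of $H$ can have degree at least three in $G$, and two of them are at distance $p+1$ exactly when they are adjacent in $H$. So $G\models\varphi$ if and only if $H$ has a clique of size $\kappa$. By (3) this can be decided in constant depth and size $O(\nu^{2c})$, contradicting Proposition~\ref{prop:rossman}.
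\end{proof}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:pram} carries over to massively parallel computation. Goodrich, Sitchinava and Zhang~\cite{GSZ} simulate one step of a PRAM of polynomial size, including summing writes, in $O(1/\gamma)$ rounds on machines with $n^\gamma$ words of memory each. On nowhere dense classes, first-order queries can therefore be evaluated and counted in a constant number of rounds with strongly sublinear local memory and total memory $O(n^{1+\eps})$. Counting the induced copies of a fixed pattern, the problem studied in~\cite{RS}, is a special case.

The running time is independent of $n$, but it depends heavily on $\varphi$, and we make no claim of practicality. Some dependence is necessary. Chen and Flum~\cite{ChenFlum} showed that a monotone class admits uniform circuits of fixed polynomial size and of depth independent of $\varphi$ only if it has bounded treedepth. The ordering algorithm of Lemma~\ref{lem:order} is much simpler than the rest and may be useful by itself. It works on any graph, given an upper bound on its weak colouring number.

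Our results stop at sparse graphs. In view of~\cite{DMT}, it is natural to ask whether Theorem~\ref{thm:dichotomy} extends to hereditary classes, with monadic dependence in place of nowhere denseness. We also do not know whether circuits of size $O(n^{1+\eps})$ suffice when the input is an edge list, because our simulation of memory access is quadratic. Finally, it would be interesting to know whether model checking on nowhere dense classes is possible in space $f(\varphi)+O(\log n)$. Lemma~\ref{lem:tree}(b) describes a whole branch of the recursion in $O(\log n)$ bits, but we do not see how to compute the order in so little space.

\end{document}
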